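\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Cocycle Super-Rigidity for pairs of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1,\Gamma_2$ be lattices in a rank one simple Lie group $G$ whose symmetric space has dimension at least five.
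We show that every measurable cocycle of the action of $\Gamma_1$ on $G/\Gamma_2$, with values in an arbitrary countable group, comes from a homomorphism.
Neither property (T) nor integrability is assumed, and real and complex hyperbolic lattices are included.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer's Cocycle Super-Rigidity Theorem \cite[Theorem~5.2.5]{zimmer} describes cocycles over arbitrary probability measure preserving actions of higher rank groups, provided that the target group is algebraic.
Popa \cite{popa1,popa2} discovered that for certain special actions, such as Bernoulli actions of Kazhdan groups, every countable target may be allowed.
We prove a theorem of this second kind for the action of a rank one lattice $\Gamma_1<G$ on a homogeneous space $G/\Gamma_2$.

Let $\Gamma_1\times\Gamma_2$ act on $G$ by $(\gamma_1,\gamma_2)g=\gamma_1g\gamma_2^{-1}$.
The cocycles of $\Gamma_1$ on $G/\Gamma_2$ are the cocycles of this action that are trivial on $\Gamma_2$, so we work with the following symmetric notion.

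\begin{defn}\label{def:CSR}
Let $\Gamma_1,\Gamma_2$ be lattices in a connected Lie group $G$, and let $\tilde\Gamma_1,\tilde\Gamma_2$ be their preimages in the universal cover $\tilde G$.
The pair $(\Gamma_1,\Gamma_2)$ is called CSR if for every countable group $\Delta$ and every measurable cocycle $\omega:(\Gamma_1\times\Gamma_2)\times G\to\Delta$
there are a homomorphism $\rho:\tilde\Gamma_1\times\tilde\Gamma_2\to\Delta$ and a measurable map $b:\tilde G\to\Delta$ such that
\[ \omega(\lambda,g)=b(\lambda g)\rho(\lambda)b(g)^{-1} \]
for every $\lambda\in\tilde\Gamma_1\times\tilde\Gamma_2$ and a.e.\ $g\in\tilde G$.
On the left, $\lambda$ and $g$ stand for their images in $\Gamma_1\times\Gamma_2$ and $G$.
\end{defn}

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple Lie group of real rank one with finite center, whose symmetric space has dimension at least $5$.
Then every pair of lattices in $G$ is CSR.
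\end{theorem}

The theorem is proved in \S\ref{sec:main}.
The groups in question are those locally isomorphic to $\SO(n,1)$ with $n\geq5$, $\SU(n,1)$ with $n\geq3$, $\Sp(n,1)$ with $n\geq2$, or $F_4^{-20}$.
The lattices need not be uniform, arithmetic or commensurable.
The statement is false for the hyperbolic plane, see Example~\ref{ex:sl2}.
Our method does not decide the three remaining rank one cases, $\SO(3,1)$, $\SO(4,1)$ and $\SU(2,1)$.

The closest earlier results with arbitrary countable targets are those of Popa and Vaes \cite{PV}, which include the action of $\SL_n(\mathbb{Z})$ on the torus for $n\geq5$,
and those on translation actions of dense subgroups, due to Ioana \cite{ioana1,ioana2}, Furman \cite{furman}, Gaboriau, Ioana and Tucker-Drob \cite{GIT}, and Drimbe and Vaes \cite{DV}.
These proofs deform the cocycle by symmetries which commute with the action, or with an extension of it, and control the deformation by property (T) or by a product structure.
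The action of $\Gamma_1$ on $G/\Gamma_2$ offers no evident deformation of this kind, and real and complex hyperbolic lattices have neither property (T) nor a product structure.
In rank one there are theorems on integrable cocycles with special targets: see \cite{CZ,FH} for $\Sp(n,1)$ and $F_4^{-20}$, and \cite{BFS} for measure equivalence cocycles of real hyperbolic lattices.
As far as we know, the problem for arbitrary countable targets was open for every pair of rank one lattices.

We induce $\omega$ to the diagonal action of $G$ on $X=G/\Gamma_1\times G/\Gamma_2$, and extend the resulting cocycle to $G\times G$.
By Lusin's Theorem, the cocycle agrees at nearby points of $X$ outside a small set.
In \S\ref{sec:conn} we shrink this set repeatedly by taking a majority vote over large spheres in the $G$-orbits.
To separate a sphere of radius $R$ one has to remove a proportion of order $e^{-R}$ of it, whereas we show in \S\ref{sec:small} that spherical averages of small sets decay like $e^{-2R}$.
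As a result, points at distance $r$ can be compared with an error of probability $O(r^\kappa)$, for some $\kappa>1$.
This is enough to lift one-parameter subgroups of $G\times G$, and \S\ref{sec:lifts} shows that such lifts fit together.

Several familiar devices are used along the way.
Comparing two nearby cocycles by averaging goes back to \cite{popa1,ioana1,furman}.
Negative powers of a norm are averaged as in \cite{EMM}, and a spectral gap for functions with small support appears in \cite{BIS}.
One-parameter subgroups are lifted as in the sewing lemma \cite{FPM}.
For assembling a cocycle or a homomorphism out of commuting subgroups, compare \cite{DK,BF}.

\begin{example}
Let $G=\Spin(n,1)$ with $n\geq5$.
This group is simply connected, so every cocycle of $\Gamma_1\times\Gamma_2$ on $G$ with countable target is cohomologous to a homomorphism.
Thus the cocycles of $\Gamma_1$ on $G/\Gamma_2$ all arise by applying a homomorphism of $\Gamma_1\times\Gamma_2$ to the pair formed by $\gamma\in\Gamma_1$ and the standard $\Gamma_2$-valued cocycle.
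This holds although both lattices have the Haagerup property, and may surject onto non-abelian free groups.
\end{example}

\begin{example}\label{ex:sl2}
Let $G=\SL_2(\mathbb{R})$ and let $\Gamma_1$ be freely generated by $\gamma$ and $\gamma'$.
A cocycle $\Gamma_1\times G/\Gamma_2\to\mathbb{Z}/2$ may be prescribed to vanish on $\gamma$ and to be any measurable function on $\gamma'$.
Since $\gamma$ acts ergodically, these cocycles are pairwise non-cohomologous, and they remain so on $\tilde G$.
There are only finitely many homomorphisms $\tilde\Gamma_1\times\tilde\Gamma_2\to\mathbb{Z}/2$, so the pair is not CSR.
\end{example}

\section{The group of lifts}\label{sec:lifts}

For the rest of the paper we fix $G$ as in Theorem~\ref{thm:main}, lattices $\Gamma_1,\Gamma_2<G$ and a countable group $\Delta$.
We choose a Cartan involution $\theta$ with maximal compact subgroup $K$, and write the restricted root decomposition as
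\[ \fg=\fg_{-2\alpha}\oplus\fg_{-\alpha}\oplus\mathfrak{m}\oplus\mathbb{R}H\oplus\fg_\alpha\oplus\fg_{2\alpha},\qquad \alpha(H)=1. \]
We let $a_t=\exp(tH)$ and let $N^\pm$ be the two horospherical subgroups.
We set
\[ Q=\dim\fg_\alpha+2\dim\fg_{2\alpha},\qquad w=1 \text{ if } \fg_{2\alpha}=0,\qquad w=2\text{ otherwise.} \]
The dimension hypothesis gives $Q\geq4$ when $w=1$ and $Q\geq6$ when $w=2$.
We use the Euclidean norm on $\fg$ defined by $\theta$ and the Killing form, scaled so that $|H|=1$.
For $g\in Ka_tK$ with $t\geq0$ we put $\|g\|=t$.
This is the displacement of the base point of the symmetric space, and $\Ad(g)$ has operator norm $e^{w\|g\|}$.

Let $L=G\times G$, with Lie algebra $\fl$, and view $G$ as the diagonal of $L$.
For $v\in L$ let $|v|$ be the distance from $v$ to $1$ in the right invariant Riemannian metric.
Then $|gvg^{-1}|\leq e^{w\|g\|}|v|$ for $g\in G$.
Let $\Lambda=\Gamma_1\times\Gamma_2$ and $X=L/\Lambda$, with its invariant probability measure $\mu$.
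By the Howe--Moore Theorem, $G$ is ergodic on $X$.
Finally, we fix a conull $G$-invariant Borel set $X_0\subset X$ and a Borel map $c:G\times X_0\to\Delta$ satisfying
$c(gg',x)=c(g,g'x)c(g',x)$ everywhere.

A \emph{lift} of $l\in L$ is a pair $(l,u)$ with $u\in L^0(X,\Delta)$.
We think of it as the map $(x,y)\mapsto(lx,u(x)y)$ of $X\times\Delta$.
The lifts form a Polish group $\cA=L^0(X,\Delta)\rtimes L$, where $L^0$ carries the topology of convergence in measure.
We denote by $\cK$ the kernel of $\cA\to L$.
For two lifts of the same element we put
\[ d\big((l,u),(l,u')\big)=\mu\{x\mid u(x)\neq u'(x)\}. \]
This is a complete metric on each fiber of $\cA\to L$, and it is invariant under left and right multiplication in $\cA$.
The cocycle defines a homomorphism $G\to\cA$, $g\mapsto\hat g=(g,c(g,\cdot))$, which is Borel and hence continuous.

\begin{defn}\label{def:exp}
An \emph{exponential} for $c$ is a map $\Phi:\fl\to\cA$ such that
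\begin{itemize}
\item $\Phi(V)$ is a lift of $\exp V$,
\item $\hat g\,\Phi(V)\,\hat g^{-1}=\Phi(\Ad(g)V)$ for all $g\in G$ and $V\in\fl$,
\item $\Phi(V)\to1$ as $V\to0$.
\end{itemize}
\end{defn}

\begin{theorem}\label{thm:extend}
If $c$ has an exponential, then there is a continuous homomorphism $\Psi:\tilde G\times\tilde G\to\cA$ which covers the projection to $L$ and satisfies $\Psi(g,g)=\hat g$ for all $g\in\tilde G$.
\end{theorem}

We need two lemmas. Both rest on the following form of Mautner's argument, which holds because $d(\cdot,1)$ is conjugation invariant:
\begin{equation}\label{eq:mautner}
\text{if $u\in\cK$ and a sequence of $\cA$-conjugates of $u$ tends to $1$, then $u=1$.}
\end{equation}
Fix an exponential $\Phi$.
For $n$ in $N^+\times N^+$ or in $N^-\times N^-$ we abbreviate $\Phi(\log n)$ to $\Phi(n)$.
Let $\cG_1<\cA$ be the group generated by $\Phi(N^+\times1)$ and $\Phi(N^-\times1)$, and define $\cG_2$ likewise using the second factor.
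These groups project onto $G\times1$ and $1\times G$.

\begin{lemma}\label{lem:commute}
The map $\Phi$ is a homomorphism on $N^+\times N^+$ and on $N^-\times N^-$, and $\Phi(n,n)=\hat n$ for $n\in N^\pm$.
The groups $\cG_1$ and $\cG_2$ commute.
\end{lemma}

\begin{proof}
Conjugation by $a_{\mp t}$ contracts $N^\pm\times N^\pm$ as $t\to\infty$.
So conjugation by $\hat a_{\mp t}$ sends the elements $\Phi(n)\Phi(n')\Phi(nn')^{-1}$ and $\hat n^{-1}\Phi(n,n)$ of $\cK$ to $1$.
The first two assertions follow from \eqref{eq:mautner}.

Let $h\in\cA$ be the value of the exponential at $(H,0)\in\fl$.
It lifts $(a_1,1)$ and commutes with every $\hat a_t$.
For $n\in N^\pm\times N^\pm$ put $n^*=(a_1,1)n(a_1,1)^{-1}$.
The conjugates of $h\Phi(n)h^{-1}\Phi(n^*)^{-1}\in\cK$ by $\hat a_{\mp t}$ tend to $hh^{-1}=1$.
Hence
\[ h\Phi(n)h^{-1}=\Phi(n^*). \]
Now take $n\in N^\pm\times1$ and $n'\in1\times N^\mp$.
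By the last formula, conjugation by $h^{\mp j}$ fixes $\Phi(n')$ and sends $\Phi(n)$ to $1$ as $j\to\infty$.
The commutator of $\Phi(n)$ and $\Phi(n')$ lies in $\cK$, so it is trivial by \eqref{eq:mautner}.
For $n\in N^\pm\times1$ and $n'\in1\times N^\pm$ the commutator is trivial by the first assertion.
\end{proof}

\begin{lemma}\label{lem:discrete}
Every $u\neq1$ in $\cG_1\cap\cK$ or in $\cG_2\cap\cK$ satisfies $d(u,1)=1$.
\end{lemma}

\begin{proof}
By symmetry assume that $u=\prod_i\Phi(n_i,1)$, with $n_i\in N^+\cup N^-$ and $\prod_in_i=1$.
Put $u'=\prod_i\Phi(1,n_i)$.
Lemma~\ref{lem:commute} gives $uu'=\prod_i\hat n_i=1$.
Thus $u\in\cG_1\cap\cG_2$, and so $u$ commutes with both $\cG_1$ and $\cG_2$.
As $\cG_1\cG_2$ projects onto $L$, the set where $u$ is non-trivial is essentially $L$-invariant.
It is therefore null or conull.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
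Since $\fg$ is simple, it has a basis of the form $V_i=\Ad(g_i)W_i$ with $g_i\in G$ and $W_i\in\fg_\alpha$.
Choose lifts $h_i\in\cG_1$ of $(g_i,1)$.
An element $g$ near $1$ is uniquely written as $\prod_i\exp(t_iV_i)$ with small $t_i$, and we set
\[ \Psi_1(g)=\prod_i h_i\,\Phi(\exp(t_iW_i),1)\,h_i^{-1}\in\cG_1. \]
This is a lift of $(g,1)$, and it tends to $1$ as $g\to1$.
The element $\Psi_1(g)\Psi_1(g')\Psi_1(gg')^{-1}$ lies in $\cG_1\cap\cK$ and tends to $1$ with $g$ and $g'$.
By Lemma~\ref{lem:discrete} it is trivial for $g,g'$ near $1$.
So $\Psi_1$ is a local homomorphism, and it extends to a continuous homomorphism $\tilde G\to\cG_1$.
The same argument shows that $\Psi_1(n)=\Phi(n,1)$ for $n\in N^\pm$ near $1$.

Define $\Psi_2:\tilde G\to\cG_2$ in the same way, and put $\Psi(g_1,g_2)=\Psi_1(g_1)\Psi_2(g_2)$.
By Lemma~\ref{lem:commute} this is a homomorphism, and $\Psi(n,n)=\hat n$ for $n\in N^\pm$ near $1$.
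Such elements generate $\tilde G$.
\end{proof}

\section{Spherical averages of small sets}\label{sec:small}

The cocycle plays no role in this section.
For an integer $R\geq4$ let
\[ B_R=\{g\in G\mid R-2\leq\|g\|\leq R+2\}, \]
and let $m_R$ be the Haar measure of $B_R$, normalized to have mass one.
It is symmetric.
A random element with law $m_R$ has the form $k'a_tk$, where $k',t,k$ are independent, $k$ and $k'$ are Haar distributed in $K$,
and $t$ has a density on $[R-2,R+2]$ which is bounded above and below independently of $R$.
For $f\in L^2(X)$ we put
\[ A_Rf(x)=\int f(gx)\,dm_R(g). \]
Constants denoted by $C$ never depend on $R$.

\begin{theorem}\label{thm:small}
For all $\eta,\delta>0$ there are $\epsilon>0$ and $R_1$ with the following property.
For every measurable $Z\subset X$ with $\mu(Z)\leq\epsilon$ there is an integer $4\leq R\leq R_1$ such that
\begin{equation}\label{eq:level}
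\mu\{x\mid A_R\one_Z(x)>\eta e^{-R}\}\leq\delta e^{-wR}\mu(Z).
\end{equation}
\end{theorem}

We recall the facts about spherical functions that will be used, see \cite{GV}.
The positive definite ones are among the functions $\varphi_\lambda$ with $\lambda\in i[0,\infty)\cup[0,Q/2]$, where $\varphi_{Q/2}=1$.
For real $\lambda$ they are positive and increase with $\lambda$.
For imaginary $\lambda$ we have $|\varphi_\lambda(a_t)|\leq\varphi_0(a_t)\leq C(1+t)e^{-Qt/2}$.
For $0<\lambda\leq Q/2$ the function $e^{(Q/2-\lambda)t}\varphi_\lambda(a_t)$ has a finite positive limit as $t\to\infty$.
By Kostant's Theorem \cite{kostant}, for $\Sp(n,1)$ with $n\geq2$ and for $F_4^{-20}$, no $\varphi_\lambda$ with $Q/2-2<\lambda<Q/2$ is positive definite.
The next two lemmas are a substitute for this gap in the other cases.

\begin{lemma}\label{lem:moment}
Let $G$ be locally isomorphic to $\SO(n,1)$, $n\geq5$, or to $\SU(n,1)$, $n\geq3$, and let $0<s<2/w$.
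Then there is $C$ such that for every unit vector $\xi\in\fl$,
\[ \int|\Ad(g)\xi|^{-s}\,dm_R(g)\leq Ce^{-wsR}. \]
\end{lemma}

\begin{proof}
Passing to the larger of the two components of $\xi$, we may take $\xi\in\fg$.
Let $P$ be the orthogonal projection onto $\fg_{w\alpha}$.
As $|\Ad(k'a_tk)\xi|\geq e^{wt}|P\Ad(k)\xi|$, it suffices to bound
\[ I(\xi)=\int_K|P\Ad(k)\xi|^{-s}\,dk \]
uniformly over unit vectors $\xi$.

\emph{The real case.}
View $\xi$ as a conformal vector field on the sphere $S^Q$.
Up to a constant factor, $I(\xi)=\int_{S^Q}|\xi(u)|^{-s}du$.
Let $|\xi(u)|$ attain its minimum $\epsilon$ at $u_0$. We may assume that $\epsilon$ is small.
Choose a rotation field $\xi'$ of norm at most $C\epsilon$ with $\xi'(u_0)=\xi(u_0)$.
Then $\xi-\xi'$ has norm close to $1$, and $|(\xi-\xi')(u)|\leq C|\xi(u)|$ for all $u$.
So we may assume that $\xi$ vanishes at $u_0$.

In stereographic coordinates $y\in\mathbb{R}^Q$ with $u_0$ at infinity, $\xi$ is the field $y_0+Ay$,
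where $A$ is the sum of a scalar and a skew symmetric matrix, and $|y_0|+\|A\|$ is comparable to $1$.
Up to a constant factor,
\[ I(\xi)=\int_{\mathbb{R}^Q}|y_0+Ay|^{-s}(1+|y|^2)^{s-Q}\,dy. \]
The two largest singular values of $A$ are equal, and $s<2$.
Hence the integral of $|y_0+Ay|^{-s}$ over the ball $|y|\leq T$ is at most $CT^Q(\|A\|T)^{-s}$.
If $|y_0|\geq2\|A\|T$, it is also at most $CT^Q|y_0|^{-s}$.
For $T\geq1$ it is therefore at most $CT^Q$.
Summing over dyadic shells gives $I(\xi)\leq C\sum_{j\geq0}2^{j(2s-Q)}$, which is finite because $2s<4\leq Q$.

\emph{The complex case.}
Here $s<1$.
Let $J$ be the standard Hermitian form of signature $(n,1)$, and let $q$ be the Hermitian form $q(z)=\operatorname{Im}J(\xi z,z)$ on $\mathbb{C}^{n+1}$.
The distance from $q$ to $\mathbb{R}J$ is bounded below, as $\xi$ is a traceless unit vector.
Up to a constant factor, $I(\xi)=\mathbb{E}|q(u,1)|^{-s}$, with $u$ uniform in the unit sphere of $\mathbb{C}^n$.

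Let $z$ be a standard complex Gaussian vector.
The joint characteristic function of $q(z)$ and $J(z)$ is $\det(1-i(\sigma q+\tau J))^{-1}$.
Conditioned on $J(z)=0$, the variable $q(z)$ has the law of $Y=r\,q(u,1)$, where $r>0$ is independent of $u$ and has a fixed Gamma distribution.
Fourier inversion in $\tau$ shows that the characteristic function of $Y$ satisfies
\[ |\mathbb{E}e^{i\sigma Y}|\leq C\int_{\mathbb{R}}\frac{d\tau}{(1+\ell_1)(1+\ell_2)(1+\ell_3)}, \]
where $\ell_1\geq\ell_2\geq\ell_3$ are the largest singular values of $\sigma q+\tau J$.
We have $\ell_1\geq|\sigma|/C$.
Fix $\sigma$, and let $\ell_2$ attain its minimum $\ell$ at $\tau_0$.
The matrix $(\tau-\tau_0)J$ has $n+1\geq4$ singular values equal to $|\tau-\tau_0|$, so Weyl's inequality gives
$|\tau-\tau_0|\leq\ell_3(\tau)+\ell$.
Thus $\ell_2\geq\ell_3\geq|\tau-\tau_0|/2$ outside the interval $|\tau-\tau_0|\leq2\ell$, while $\ell_2\geq\ell$ inside it.
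It follows that $\int(1+\ell_2)^{-1}(1+\ell_3)^{-1}d\tau\leq8$, and so $|\mathbb{E}e^{i\sigma Y}|\leq C/(1+|\sigma|)$.
Therefore
\[ \mathbb{E}r^{-s}\cdot\mathbb{E}|q(u,1)|^{-s}=\mathbb{E}|Y|^{-s}\leq C\int_{\mathbb{R}}|\sigma|^{s-1}\,|\mathbb{E}e^{i\sigma Y}|\,d\sigma\leq C. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:essential}
Let $G$ be as in Lemma~\ref{lem:moment}.
Let $Z_j\subset X$ satisfy $0<\mu(Z_j)\to0$, and put $f_j=\mu(Z_j)^{-1/2}\one_{Z_j}$.
For every $0<\beta<2$ there is $C$ such that, for all $R$,
\[ \limsup_{j\to\infty}\|A_Rf_j\|_2\leq Ce^{-\beta R}. \]
\end{lemma}

\begin{proof}
Fix $R$.
Outside a large compact set, $G/\Gamma_1$ is a finite union of cusps \cite{GR}, whose number does not depend on $R$.
If the compact set is large enough, then for each of these cusps $U$ the set $B_RU$ embeds in a cover $G/\Gamma'$ with $\Gamma'$ amenable.
The representation of $G$ on $L^2(G/\Gamma')\otimes L^2(G/\Gamma_2)$ is tempered.
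So on functions supported in $U\times G/\Gamma_2$ the norm of $A_R$ is at most
$\int\varphi_0\,dm_R\leq CRe^{-QR/2}\leq Ce^{-\beta R}$.
The cusps of $G/\Gamma_2$ are treated in the same way.
We may thus replace $f_j$ by its restriction to a fixed compact subset of $X$.

The sequences $f_j$ and $h_j=A_Rf_j$ now have supports in a fixed compact set, have norm at most $1$, and tend weakly to $0$.
Pass to a subsequence along which $\|h_j\|_2$ tends to its upper limit $a$.
By \cite{gerard}, a further subsequence has microlocal defect measures.
These are positive measures $\nu,\nu'$ on the cosphere bundle of $X$ such that, for every properly supported pseudo-differential operator $D$ of order zero with principal symbol $\chi$,
\[ \|Df_j\|_2^2\to\int|\chi|^2d\nu,\qquad\|Dh_j\|_2^2\to\int|\chi|^2d\nu'. \]
The mass of $\nu$ is at most $1$ and that of $\nu'$ is $a^2$.

The action of $L$ and the Killing form identify $T^*X$ with $X\times\fl$, on which $g\in G$ acts by $(x,\xi)\mapsto(gx,\Ad(g)\xi)$.
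Put $s=\beta/w$ and
\[ \chi_g(\xi)=\big(|\xi|/|\Ad(g)\xi|\big)^{s/2}. \]
Let $D_g$ be an operator with principal symbol $\chi_g$, and let $\pi(g)f=f\circ g^{-1}$.
Since $\chi_{g^{-1}}(\Ad(g)\xi)\,\chi_g(\xi)=1$, the operator $D_{g^{-1}}^*\pi(g)D_g\pi(g)^{-1}-1$ has order $-1$.
It therefore sends $\pi(g)f_j$ to a sequence tending to $0$ in norm.
So for each fixed $g$,
\[ \limsup_j|\langle\pi(g)f_j,h_j\rangle|=\limsup_j|\langle\pi(g)D_gf_j,D_{g^{-1}}h_j\rangle|
\leq\Big(\int\chi_g^2\,d\nu\int\chi_{g^{-1}}^2\,d\nu'\Big)^{1/2}. \]
Integrate against the symmetric measure $m_R$, and apply Fatou's Lemma, the Cauchy--Schwarz inequality and Lemma~\ref{lem:moment}.
We obtain $a^2=\lim\langle A_Rf_j,h_j\rangle\leq Ce^{-\beta R}a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Suppose that the theorem fails.
Then there are sets $Z_j$ with $0<\mu(Z_j)\leq1/j$ which violate \eqref{eq:level} for all integers $4\leq R\leq j$.
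Put $f_j=\mu(Z_j)^{-1/2}\one_{Z_j}$.

Assume first that $w=1$.
Apply Chebyshev's inequality and Lemma~\ref{lem:essential} with $\beta=7/4$.
For fixed $R$ and large $j$, the left hand side of \eqref{eq:level} is at most $C\eta^{-2}e^{-3R/2}\mu(Z_j)$.
This is a contradiction when $R$ is large.

Assume now that $w=2$, and put $\lambda_0=Q/2-2>0$.
Let $\nu_j$ be the spherical spectral measure of the $K$-average of $f_j$, and pass to a subsequence which converges vaguely to a measure $\nu$ of mass at most $1$.
The functions
\[ \psi_R(\lambda)=e^{2R}\int\varphi_\lambda\,dm_R \]
are continuous and vanish at infinity. Hence
\begin{equation}\label{eq:spectral}
\|e^{2R}A_Rf_j\|_2^2\to\int|\psi_R|^2d\nu,\qquad
\|e^{2R}A_Rf_j-e^{2R'}A_{R'}f_j\|_2^2\to\int|\psi_R-\psi_{R'}|^2d\nu.
\end{equation}

We claim that $\nu((\lambda_0,Q/2])=0$.
For $\Sp(n,1)$ and $F_4^{-20}$, Kostant's Theorem and ergodicity show that $\nu_j$ gives this open set the mass $|\langle f_j,1\rangle|^2=\mu(Z_j)$, which tends to $0$.
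For $\SU(n,1)$, let $\lambda_0<\lambda_1\leq Q/2$.
On $[\lambda_1,Q/2]$ we have $\psi_R\geq e^{(\lambda_1-\lambda_0)R}/C$.
By Lemma~\ref{lem:essential} and \eqref{eq:spectral}, the norm of $\psi_R$ in $L^2(\nu)$ grows subexponentially.
So $\nu([\lambda_1,Q/2])=0$, and the claim follows.

Outside $(\lambda_0,Q/2]$ we have $|\varphi_\lambda|\leq\varphi_{\lambda_0}$, so the functions $\psi_R$ are uniformly bounded there.
They also converge pointwise as $R\to\infty$, to a constant at $\lambda_0$ and to $0$ elsewhere.
They thus form a Cauchy sequence in $L^2(\nu)$.
Choose $R'$ and then $R>R'$ such that
\[ \int|\psi_R-\psi_{R'}|^2d\nu<\delta\eta^2/4\qquad\text{and}\qquad e^{2R'}\leq\eta e^R/2. \]
Since $A_{R'}\one_{Z_j}\leq1$, wherever $A_R\one_{Z_j}>\eta e^{-R}$ we have
\[ e^{2R}A_R\one_{Z_j}-e^{2R'}A_{R'}\one_{Z_j}>\eta e^R/2. \]
By Chebyshev's inequality and \eqref{eq:spectral}, for large $j$ this happens on a set of measure less than $\delta e^{-2R}\mu(Z_j)$.
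This contradicts the choice of $Z_j$.
\end{proof}

\section{Partial connections}\label{sec:conn}

We return to the cocycle $c$, and let $S=\{s\in G\mid\|s\|\leq1\}$.
This compact set generates $G$.

\begin{defn}\label{def:conn}
A \emph{partial connection} $(Y,r,f)$ consists of a Borel set $Y\subset X_0$, a number $r>0$, and a Borel function $f(v,x)\in\Delta$, defined for those $(v,x)\in L\times X$ with $|v|<r$ and $x,vx\in Y$, such that:
\begin{enumerate}[label=(\roman*)]
\item $f(v'v,x)=f(v',vx)f(v,x)$ whenever all three terms are defined;
\item $c(s,vx)f(v,x)=f(svs^{-1},sx)c(s,x)$ for $s\in S$, whenever both values of $f$ are defined;
\item $\mu\{x\mid f(v,x)\text{ is defined and non-trivial}\}\to0$ as $v\to1$.
\end{enumerate}
Its \emph{defect} is $\mu(X\setminus Y)$.
For $|v|<r$ we let $T_f(v)=(v,f(v,\cdot))\in\cA$, where $f$ is taken to be trivial wherever it is not defined.
\end{defn}

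Partial connections will be used to prove the following regularity statement.
The point of it is that the exponent is larger than one.

\begin{theorem}\label{thm:holder}
There are $\kappa>1$, $C>0$ and lifts $T(v)\in\cA$ of the elements $v\in L$ near $1$, such that $T(v)\to1$ as $v\to1$ and
\begin{align}
d\big(T(v')T(v),\,T(v'v)\big)&\leq C(|v|+|v'|)^\kappa,\label{eq:mult}\\
d\big(\hat s\,T(v)\,\hat s^{-1},\,T(svs^{-1})\big)&\leq C|v|^\kappa\label{eq:equiv}
\end{align}
for all $s\in S$ and all $v,v'$ sufficiently close to $1$.
\end{theorem}

The proof rests on three lemmas.

\begin{lemma}\label{lem:lusin}
There are partial connections with arbitrarily small defect.
\end{lemma}

\begin{proof}
Let $S_2=\{g\mid\|g\|\leq2\}$.
By Lusin's Theorem there is a compact set $Y\subset X_0$, of measure as close to $1$ as we like, on which the map $x\mapsto c(\cdot,x)\in L^0(S_2,\Delta)$ is continuous, hence uniformly continuous.
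So there is $r>0$ such that, for $|v|<r$ and $x,vx\in Y$, the set of $g\in S_2$ with $c(g,x)\neq c(g,vx)$ has less than half the Haar measure of $S$.

We take $f$ to be trivial. Only (ii) needs checking.
Assume that $x,vx,sx,svx\in Y$ and $|v|,|svs^{-1}|<r$.
Then some $g\in S$ satisfies both $c(gs,x)=c(gs,vx)$ and $c(g,sx)=c(g,svx)$.
The cocycle identity gives $c(s,x)=c(s,vx)$.
\end{proof}

\begin{lemma}\label{lem:majority}
There is a constant $C_0$ with the following property.
Let $R\geq4$, let $\Omega\subset B_R$ be a Borel set, and let $\phi:\Omega\to\Delta$ be a Borel map such that $\phi(g)=\phi(g')$ whenever $g'g^{-1}\in S$.
Then $\phi$ is constant on a set of $m_R$-measure at least $1-C_0e^Rm_R(B_R\setminus\Omega)$.
\end{lemma}

\begin{proof}
The space $\mathfrak{h}=\mathfrak{m}\oplus\{V+\theta V\mid V\in\fg_\alpha\}$ generates the Lie algebra of the compact connected group $K$.
So every $h\in K$ is a product of a bounded number of elements $\exp V$ with $V\in\mathfrak{h}$ and $|V|\leq1$.
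For such $V$ and $t\geq0$ we have $|\Ad(a_t)V|\leq e^t$.
Subdividing, we find an integer $N\leq Ce^R$ and, for each $h\in K$, a sequence $1=h_0,h_1,\dots,h_N=h$ in $K$ such that
\[ \|a_th_{j+1}h_j^{-1}a_{-t}\|\leq1/2\qquad\text{for }0\leq t\leq R+2. \]
We may assume that $N\geq8$.

Two independent elements with law $m_R$ can be written as $g=k_1a_tk$ and $g'=k_2a_{t'}hk$, where $k_1,k_2,k,h,t,t'$ are independent and the first four are Haar distributed in $K$.
Condition on $h$, and put
\[ g_j=k_1a_{t_j}h_jk,\qquad t_j=(1-j/N)t+(j/N)t'. \]
Consecutive terms of the sequence $g=g_0,g_1,\dots,g_N,g'$ differ on the left by elements of $S$.
Each $t_j$ has a bounded density on $[R-2,R+2]$, and $h_jk$ is Haar distributed.
So the law of every term is at most $Cm_R$.
Hence, with probability at least $1-C_0e^Rm_R(B_R\setminus\Omega)$, all the terms lie in $\Omega$, and then $\phi(g)=\phi(g')$.
Writing $p_y=m_R(\phi^{-1}(y))$, we conclude that
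\[ \max_yp_y\geq\sum_yp_y^2\geq1-C_0e^Rm_R(B_R\setminus\Omega).\qedhere \]
\end{proof}

\begin{lemma}\label{lem:improve}
There is $\eta>0$ with the following property.
Let $(Y,r,f)$ be a partial connection with defect $\epsilon$, let $R\geq4$ be an integer, and put
\[ Y'=\{x\in X_0\mid A_R\one_{X\setminus Y}(x)\leq\eta e^{-R}\},\qquad r'=e^{-w(R+2)}r,\qquad\epsilon'=\mu(X\setminus Y'). \]
Then there is a partial connection $(Y',r',f')$ such that
\begin{equation}\label{eq:close}
d\big(T_f(v),T_{f'}(v)\big)\leq4(R+3)\epsilon+2\epsilon'\qquad\text{for }|v|<r'.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_R'=\{g\mid R-1\leq\|g\|\leq R+1\}$.
There is $0<c_0\leq1$ with $m_R(B_R')\geq c_0$ for all $R$.
Choose $\eta$ so that $2C_0\eta<c_0/3$.

Let $|v|<r'$ and $x,vx\in Y'$.
On the set $\Omega_{v,x}=\{g\mid\|g\|\leq R+2,\ gx\in Y,\ gvx\in Y\}$ we may define
\[ \phi_{v,x}(g)=c(g,vx)^{-1}f(gvg^{-1},gx)\,c(g,x). \]
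Condition (ii) for $f$ says that
\begin{equation}\label{eq:const}
\phi_{v,x}(g)=\phi_{v,x}(g')\qquad\text{for }g,g'\in\Omega_{v,x}\text{ with }g'g^{-1}\in S.
\end{equation}
By the definition of $Y'$ we have $m_R(B_R\setminus\Omega_{v,x})\leq2\eta e^{-R}$.
So Lemma~\ref{lem:majority} gives a value, which we call $f'(v,x)$, taken by $\phi_{v,x}$ on a set $M_{v,x}\subset B_R$ of measure greater than $1-c_0/3$.
This value is unique, and it is a Borel function of $(v,x)$.

We check the three conditions for $f'$.
The sets $M_{v'v,x}$, $M_{v',vx}$ and $M_{v,x}$ have a common point $g$, at which $\phi_{v'v,x}=\phi_{v',vx}\phi_{v,x}$. This gives (i).

Let $s\in S$.
Both $B_R'$ and $B_R's$ are contained in $B_R$, and right translation preserves Haar measure.
So there is $g\in B_R'$ with $g\in M_{svs^{-1},sx}$ and $gs\in M_{v,x}$.
The cocycle identity gives
\[ c(s,vx)\,\phi_{v,x}(gs)=\phi_{svs^{-1},sx}(g)\,c(s,x), \]
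which is (ii).

If $f'(v,x)$ is non-trivial, then for each $g\in M_{v,x}$ either $c(g,vx)\neq c(g,x)$ or $f(gvg^{-1},gx)$ is non-trivial.
For fixed $g$, each of these events has $\mu$-measure tending to $0$ as $v\to1$.
Fubini's Theorem and bounded convergence give (iii).

It remains to prove \eqref{eq:close}.
Fix $v$, and let $W$ be the set of $x$ with $x,vx\in Y'$ at which $f(v,x)$ is undefined or differs from $f'(v,x)$.
For $g=k'a_tk\in B_R$ put $g_0=1$ and $g_j=k'a_{jt/(R+2)}k$ for $1\leq j\leq R+2$.
If $x\in W$ and $g\in M_{v,x}$, then some $g_j$ lies outside $\Omega_{v,x}$, since otherwise \eqref{eq:const} would give $f(v,x)=\phi_{v,x}(1)=\phi_{v,x}(g)=f'(v,x)$.
For fixed $g$, the set of $x$ for which some $g_jx$ or $g_jvx$ lies outside $Y$ has measure at most $2(R+3)\epsilon$.
As $m_R(M_{v,x})\geq1/2$, Fubini's Theorem gives $\mu(W)\leq4(R+3)\epsilon$.
The two lifts agree outside $W\cup\{x\mid x\notin Y'\text{ or }vx\notin Y'\}$.
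\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Take $\eta$ from Lemma~\ref{lem:improve} and $\delta=e^{-2w}/2$, and let $\epsilon$ and $R_1$ be given by Theorem~\ref{thm:small}.
By Lemma~\ref{lem:lusin} there is a partial connection $(Y_0,r_0,f_0)$ with defect $\epsilon_0\leq\epsilon$.
Given $(Y_k,r_k,f_k)$ with defect $\epsilon_k\leq\epsilon$, choose $R\leq R_1$ by applying Theorem~\ref{thm:small} to $X\setminus Y_k$,
and obtain $(Y_{k+1},r_{k+1},f_{k+1})$ from Lemma~\ref{lem:improve}.
With $\vartheta=e^{-w(R_1+2)}$ we get
\[ \vartheta\leq\frac{r_{k+1}}{r_k}\leq\frac12,\qquad\epsilon_{k+1}\leq\frac12\cdot\frac{r_{k+1}}{r_k}\,\epsilon_k. \]
Define $\kappa>1$ by $\vartheta^{\kappa-1}=1/2$.
Since $r_k/r_0\geq\vartheta^k$, we have
\begin{equation}\label{eq:defect}
\epsilon_k\leq2^{-k}\epsilon_0\,r_k/r_0\leq\epsilon_0(r_k/r_0)^\kappa.
\end{equation}

Write $T_k=T_{f_k}$. Put $T(1)=1$, and $T(v)=T_k(v)$ for $r_{k+1}\leq|v|<r_k$.
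Summing \eqref{eq:close} along the sequence gives
\begin{equation}\label{eq:TTk}
d\big(T(v),T_k(v)\big)\leq C\epsilon_k\qquad\text{whenever }|v|<r_k.
\end{equation}
By (iii), $T_k(v)\to1$ as $v\to1$ for each $k$.
Since $\epsilon_k\to0$, it follows that $T(v)\to1$.

Given $0<\varrho<r_0$, choose $k$ with $r_{k+1}\leq\varrho<r_k$.
Then $\epsilon_k\leq C\varrho^\kappa$ by \eqref{eq:defect}.
If $|v|+|v'|\leq\varrho$, then (i) gives
\[ d\big(T_k(v')T_k(v),T_k(v'v)\big)\leq3\epsilon_k. \]
If $e^w|v|\leq\varrho$ and $s\in S$, then (ii) gives
\[ d\big(\hat s\,T_k(v)\,\hat s^{-1},T_k(svs^{-1})\big)\leq4\epsilon_k. \]
Together with \eqref{eq:TTk}, these prove \eqref{eq:mult} and \eqref{eq:equiv}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $\omega:\Lambda\times G\to\Delta$ be a measurable cocycle.
As $\Lambda$ is countable, we may assume that $\omega$ is Borel and satisfies the cocycle identity everywhere on a conull $\Lambda$-invariant Borel set $G_0\subset G$.

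We first induce $\omega$ to $X$.
The map $p:L\to G$, $p(g_1,g_2)=g_1^{-1}g_2$, identifies $G\backslash L$ with $G$, and $p(l\lambda^{-1})=\lambda\,p(l)$ for $\lambda\in\Lambda$.
Fix a Borel fundamental domain for the right action of $\Lambda$ on $L$.
For $l\in L$ let $\lambda_l\in\Lambda$ be the element for which $l\lambda_l^{-1}$ lies in this domain.
On $p^{-1}(G_0)$ put $D(l)=\omega(\lambda_l,p(l))$.
The cocycle identity gives
\begin{equation}\label{eq:D}
D(l\lambda^{-1})=D(l)\,\omega(\lambda,p(l))^{-1}.
\end{equation}
Since $p(gl)=p(l)$ for $g\in G$, the formula
\[ c(g,l\Lambda)=D(gl)D(l)^{-1} \]
does not depend on the representative $l$.
It defines a Borel cocycle of $G$ on the conull invariant set $X_0=p^{-1}(G_0)/\Lambda$, as required in \S\ref{sec:lifts}.

We next show that $c$ has an exponential.
Let $T$ and $\kappa$ be given by Theorem~\ref{thm:holder}.
For $V\in\fl$ and large $j$ put
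\[ \Phi_j(V)=T\big(\exp(2^{-j}V)\big)^{2^j}, \]
which is a lift of $\exp V$.
By \eqref{eq:mult} and the invariance of $d$,
\[ d\big(\Phi_j(V),\Phi_{j+1}(V)\big)\leq C\,2^j(2^{-j}|V|)^\kappa. \]
As $\kappa>1$, the lifts $\Phi_j(V)$ converge to a lift $\Phi(V)$.
For small $V$ the same estimate gives $d(\Phi(V),T(\exp V))\leq C|V|^\kappa$, so $\Phi(V)\to1$ as $V\to0$.
By \eqref{eq:equiv}, for $s\in S$ we have
\[ d\big(\hat s\,\Phi_j(V)\,\hat s^{-1},\Phi_j(\Ad(s)V)\big)\leq C\,2^j(2^{-j}|V|)^\kappa\longrightarrow0. \]
Since $S$ generates $G$, the map $\Phi$ is an exponential.

Let $\tilde L=\tilde G\times\tilde G$ and $\tilde\Lambda=\tilde\Gamma_1\times\tilde\Gamma_2$, so that $X=\tilde L/\tilde\Lambda$.
Theorem~\ref{thm:extend} now provides a continuous homomorphism $\Psi:\tilde L\to\cA$.
Its $L^0$-component has a jointly measurable version $\bar c:\tilde L\times X\to\Delta$.
This is a cocycle, and its restriction to the diagonal copy of $\tilde G$ is $c$.

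It remains to untwist $\bar c$, using that $\tilde L$ is transitive on $X$.
By Fubini's Theorem there is $y_0\in\tilde L$ such that the measurable function $E(y)=\bar c(yy_0^{-1},y_0\tilde\Lambda)$ satisfies
\begin{equation}\label{eq:E}
\bar c(l,y\tilde\Lambda)=E(ly)E(y)^{-1}
\end{equation}
for a.e.\ $(l,y)\in\tilde L\times\tilde L$.
Both sides are continuous in $l$ for local convergence in measure, so \eqref{eq:E} holds for every $l$ and a.e.\ $y$.
For $\lambda\in\tilde\Lambda$, it follows that $y\mapsto E(y\lambda^{-1})^{-1}E(y)$ is invariant under left translations.
It is thus essentially equal to a constant $\rho(\lambda)$, and $\rho:\tilde\Lambda\to\Delta$ is a homomorphism.

Regard $D$ as a function on $\tilde L$.
Comparing \eqref{eq:E} with the definition of $c$, we see that $y\mapsto D(y)^{-1}E(y)$ is invariant under the diagonal copy of $\tilde G$ acting on the left.
Hence it agrees a.e.\ with $b\circ\tilde p$ for a measurable map $b:\tilde G\to\Delta$, where $\tilde p(g_1,g_2)=g_1^{-1}g_2$.
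By \eqref{eq:D} and the definition of $\rho$,
\[ b(\lambda g)=\omega(\lambda,g)\,b(g)\,\rho(\lambda)^{-1} \]
for every $\lambda\in\tilde\Lambda$ and a.e.\ $g\in\tilde G$.
This is the identity of Definition~\ref{def:CSR}, and the proof is complete.
\qed

\end{document}
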